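# Selberg's bound for the weighted Hilbert inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be the optimal constant in the Montgomery–Vaughan weighted Hilbert inequality. We prove that $3.15<C<3.19$. The previous bounds were $\pi+1.68\cdot10^{-8}$ and $4.1325\ldots$. In particular we prove, and improve, the bound $3.2$ that Selberg announced without leaving a proof. The upper bound rests on an exact duality between weighted Hilbert inequalities and partitions of unity. We also show that the constant $\pi$ fails already for the frequencies $\log n$, and we find the sharp constant when the weights come from disjoint intervals.

## 1. Introduction

For distinct real numbers $\lambda_1,\dots,\lambda_N$, $N\ge2$, put $\delta_n=\min_{m\ne n}|\lambda_m-\lambda_n|$. Let $C$ be the least absolute constant such that

$$
\Big|\sum_{m\ne n}\frac{z_m\overline{z_n}}{\lambda_m-\lambda_n}\Big|\le C\sum_n\frac{|z_n|^2}{\delta_n}\qquad(z_n\in\mathbb C). \tag{1}
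$$

### Previous results

For equally spaced points the sharp constant is $\pi$, by Schur [Sc]. Montgomery and Vaughan [MV2] proved $C\le3\pi/2$ and asked whether $C=\pi$. The best upper bound since 1984 has been Preissmann's [P],

$$C\le\pi\sqrt{1+\tfrac23\sqrt{6/5}}=4.1325\ldots$$

Selberg said that he could prove $C\le3.2$, but no record of his argument is known [M1, p. 557], [M2, p. 145]. Yangjit [Y] showed that the reduction used in [MV2] and [P] cannot give a constant below $3.19497$. A different, Fourier-analytic method of Carneiro and Littmann [CL] gives $2\pi$.

Recently Rodgers [R] disproved $C=\pi$. His lower bound is approximately $\pi+1.68\cdot10^{-8}$, and his numerical experiments suggested that $C$ may be about $3.143$.

### New results

**Theorem 1.** $\;3.15<C<3.19$.

Thus Selberg's bound is true, $C$ lies below Yangjit's barrier, and $C$ is larger than the experiments suggested. We do not determine its exact value.

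The upper bound improves the two standard applications of (1).

**Corollary.** (a) For $T>0$,
$$\Big|\int_0^T\Big|\sum_na_ne^{i\lambda_nt}\Big|^2dt-T\sum_n|a_n|^2\Big|\le6.38\sum_n\frac{|a_n|^2}{\delta_n}.$$

(b) Let $x_1,\dots,x_R$ be distinct modulo $1$, let $\delta_r=\min_{s\ne r}\|x_r-x_s\|$, and let $S(x)=\sum_{n=M+1}^{M+N}a_ne^{2\pi inx}$. Then
$$\sum_r\frac{|S(x_r)|^2}{N+1.016\,\delta_r^{-1}}\le\sum_n|a_n|^2 .$$

The weighted large sieve of [MV1] has $3/2$ in place of $1.016$, and Preissmann's bound gives $1.316$.

Our main tool describes all weights $p_n$ for which

$$
\Big|\sum_{m\ne n}\frac{z_m\overline{z_n}}{\lambda_m-\lambda_n}\Big|\le\sum_np_n|z_n|^2\qquad(z_n\in\mathbb C). \tag{2}
$$

**Theorem 2.** Let $\rho_1,\dots,\rho_N:\mathbb R\to[0,1]$ be measurable, with $\sum_n\rho_n\le1$ almost everywhere. If the numbers

$$
p_n=\frac1{2\pi}\int_{\mathbb R}\frac{\log(1/\rho_n(t))}{(t-\lambda_n)^2}\,dt \tag{3}
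$$

are finite, then (2) holds. Conversely, if (2) holds strictly for all $z\neq0$, then the $p_n$ have the form (3) for some such functions $\rho_n$.

The method for the lower bound gives two further results. The first concerns the frequencies of Dirichlet polynomials.

**Theorem 3.** There are no constants $K,\eta>0$ such that (2) holds for all $N$ with $\lambda_n=\log n$ and $p_n=\pi n+Kn^{1-\eta}$. In particular, (1) with the constant $\pi$ is false for $\lambda_n=\log n$ when $N$ is large.

**Theorem 4.** If the $\lambda_n$ are the midpoints of disjoint open intervals $J_n$, then (2) holds with $p_n=4/|J_n|$. The constant $4$ is best possible.

Every numerical value in the proofs comes from an explicit elementary expression and can be checked with a calculator.

### Notation

For a finite set $X\subset\mathbb R$ and a function $p:X\to\mathbb R$, let $L=L(X,p)$ be the Hermitian matrix with

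$$L_{xx}=p(x),\qquad L_{xy}=\frac{i}{x-y}\quad(x\ne y).$$

The sum in (2) is purely imaginary and changes sign when $z$ is conjugated. So (2) says exactly that $L\ge0$, where $X=\{\lambda_n\}$ and $p(\lambda_n)=p_n$. Write $D=\operatorname{diag}(x)_{x\in X}$, and let $\mathbf 1$ be the vector of ones. Then

$$
[D,L]=DL-LD=i(\mathbf 1\mathbf 1^*-\mathrm{Id}). \tag{4}
$$

## 2. Proof of Theorem 2

**Sufficiency.** We use the classical Pick kernel argument at boundary points. For the basic facts about outer functions and the Hardy space $H^2$ of the upper half-plane, see [G, Chapter II].

Since (3) is finite, $\log\rho_n(t)/(1+t^2)$ is integrable. So there is a bounded outer function $f_n$ in the upper half-plane with $|f_n|^2=\rho_n$ almost everywhere on $\mathbb R$. By the Poisson formula,

$$
|f_n(\lambda_n+i\varepsilon)|^2=\exp\Big(-\frac\varepsilon\pi\int\frac{\log(1/\rho_n(t))}{(t-\lambda_n)^2+\varepsilon^2}\,dt\Big)\ge e^{-2\varepsilon p_n}. \tag{5}
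$$

By Cauchy–Schwarz on $\mathbb R$, the map $(g_k)\mapsto\sum_kf_kg_k$ is a contraction from $(H^2)^N$ to $H^2$. Applying its adjoint to linear combinations of reproducing kernels shows that the matrix

$$
P_{mn}=\frac{i}{w_m-\overline{w_n}}\Big(1-\sum_kf_k(w_m)\overline{f_k(w_n)}\Big),\qquad w_n=\lambda_n+i\varepsilon,
$$

is positive semidefinite.

In particular $\sum_k|f_k(w_n)|^2\le1$. With (5), this gives $f_k(w_n)\to0$ as $\varepsilon\to0$ whenever $k\ne n$. Hence $P_{mn}\to i/(\lambda_m-\lambda_n)$ for $m\ne n$. Also, by (5),

$$P_{nn}\le\frac{1-e^{-2\varepsilon p_n}}{2\varepsilon}\le p_n.$$

Raise the diagonal entries to $p_n$ and let $\varepsilon\to0$. This gives $L\ge0$.

**Necessity.** Suppose $L>0$, and put $M=L^{-1}$ and $z=M\mathbf 1$. By (4), $[D,M]=-i(zz^*-M^2)$. The left side has zero diagonal, so $|z_n|^2=(M^2)_{nn}>0$. Define

$$
f(w)=1-i\sum_n\frac{z_n}{w-\lambda_n}=\frac{\det(w-D-iz\mathbf 1^*)}{\det(w-D)} .
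$$

By (4), $D+iz\mathbf 1^*=M(D+iM)M^{-1}$. Since $M>0$, all zeros $\zeta$ of $f$ lie in the open upper half-plane.

The equation $Lz=\mathbf 1$ says that

$$
g_n(w):=\frac{(w-\lambda_n)f(w)}{-iz_n}=1+ip_n(w-\lambda_n)+O\big((w-\lambda_n)^2\big).
$$

Comparing principal parts, we get $|f(t)|^2=1+\sum_n|z_n|^2/(t-\lambda_n)^2$ for real $t$. So the functions $\rho_n=|g_n|^{-2}$ have sum at most $1$.

Finally, factor the rational function $g_n$, whose poles are real, and use the elementary integral

$$\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb R}\log|1-t/a|^2\,\frac{dt}{t^2}=|\operatorname{Im}(1/a)|\qquad(a\ne0).$$

The right side of (3) becomes $\sum_\zeta\operatorname{Im}\,(\lambda_n-\zeta)^{-1}=\operatorname{Im}g_n'(\lambda_n)=p_n$. ∎

## 3. The upper bound

We build the functions $\rho_n$ by stick-breaking. At a location $t$, the points $\lambda_k$ take turns, nearest first, and each takes a fraction of what remains of a unit mass. The fraction depends only on $|t-\lambda_k|/\delta_k$. The logarithm in (3) then turns $p_n$ into a sum of two-point terms.

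Put

$$
\ell_0(y)=\frac{9}{2y(y+8)},\qquad
\ell(y)=\begin{cases}\log\dfrac{4+6y^2}{13y^2},&0<y<\frac12,\\[2mm] \ell_0(y),&y\ge\frac12.\end{cases}
$$

The function $\ell$ is positive. Define

$$
I=\int_0^\infty\log\frac1{1-e^{-\ell(y)}}\,\frac{dy}{y^2},\qquad
F(x)=\int_{-1/2}^\infty\frac{\ell(|u|/x)}{(1+u)^2}\,du,\qquad
G(x)=F(x)+\frac{A}{1+x},
$$

where $A=5.54$. The following lemma is proved in Section 4.

**Lemma 5.** We have $I<4.379$. Moreover, $G(x)\le A$ for $0<x\le0.51$, and $G(x)\le5.642$ for $0<x\le1$.

**Proof that $C<3.19$.** Set

$$
\rho_n(t)=\Big(1-e^{-\ell(|t-\lambda_n|/\delta_n)}\Big)\prod_{k:\ |t-\lambda_k|<|t-\lambda_n|}e^{-\ell(|t-\lambda_k|/\delta_k)} .
$$

For all but finitely many $t$, the distances $|t-\lambda_k|$ are positive and distinct. For such $t$ the sum over $n$ telescopes:

$$\sum_n\rho_n(t)=1-\prod_ke^{-\ell(|t-\lambda_k|/\delta_k)}\le1.$$

Substitute $t=\lambda_k+(\lambda_k-\lambda_n)u$ in the contribution of the $k$th factor to (3). The condition $|t-\lambda_k|<|t-\lambda_n|$ becomes $u>-1/2$, and we obtain

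$$
2\pi p_n=\frac{2I}{\delta_n}+\sum_{k\ne n}\frac1{|\lambda_k-\lambda_n|}\,F\Big(\frac{\delta_k}{|\lambda_k-\lambda_n|}\Big). \tag{6}
$$

Consider the points on one side of $\lambda_n$. Let $d_1<d_2<\cdots$ be their distances from $\lambda_n$, and let $\eta_1,\eta_2,\dots$ be the corresponding values of $\delta_k$. Then

$$d_1\ge\max(\delta_n,\eta_1),\qquad d_j-d_{j-1}\ge\max(\eta_{j-1},\eta_j)\quad(j\ge2).$$

Put $x_j=\eta_j/d_j\in(0,1]$ and $e_j=d_j+\eta_j$. By the definition of $G$,

$$
\frac{F(x_j)}{d_j}=\frac{G(x_j)}{d_j}-\frac A{e_j}. \tag{7}
$$

We claim that $G(x_j)/d_j\le A/e_{j-1}$ for $j\ge2$.

- If $x_j\le0.51$, this follows from $G(x_j)\le A$ and $e_{j-1}\le d_j$.
- If $x_j>0.51$, then $e_{j-1}\le2d_{j-1}\le2(d_j-\eta_j)<0.98\,d_j$. The claim follows because $0.98\cdot5.642<A$.

So the sum of (7) over $j$ telescopes, and it is at most $G(x_1)/d_1\le5.642/\delta_n$. The same bound holds on the other side of $\lambda_n$. By (6) and Theorem 2,

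$$C\le\frac{4.379+5.642}{\pi}=3.18978\ldots\qquad∎$$

**Proof of the Corollary.** The deductions are the standard ones [MV1, MV2, M1]. For (a), expand the square and apply (1) at both endpoints of the integral.

For (b), apply (1) to the points $x_r+k$, $1\le k\le K$, with coefficients $(-1)^kz_r$. Dividing by $K$ and letting $K\to\infty$ gives

$$\Big|\sum_{r\ne s}\frac{z_r\overline{z_s}}{\sin\pi(x_r-x_s)}\Big|\le\frac C\pi\sum_r\frac{|z_r|^2}{\delta_r}.$$

Summing a geometric series then yields

$$\sum_{n=M+1}^{M+N}\Big|\sum_rz_re^{2\pi inx_r}\Big|^2\le\sum_r\Big(N+\frac C{\pi\delta_r}\Big)|z_r|^2.$$

Since $C/\pi<1.016$, part (b) follows by duality. ∎

## 4. Proof of Lemma 5

### Step 1: the integral $I$

On $(0,\frac12)$ we have $1-e^{-\ell(y)}=(4-7y^2)/(4+6y^2)$. Integrating by parts, this range contributes

$$
-2\log\frac{22}9+\sqrt6\arctan\frac{\sqrt6}4+\sqrt7\operatorname{artanh}\frac{\sqrt7}4<1.66262 .
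$$

On the remaining range put $v=1/y\in(0,2]$ and $h=\ell_0(1/v)=9v^2/(2+16v)\le18/17$. We have
$$1-e^{-h}=2e^{-h/2}\sinh(h/2)\ge he^{-h/2}(1+h^2/24)$$
and $\log(1+h^2/24)\ge h^2/(24+h^2)$. Therefore

$$-\log(1-e^{-h})\le-\log h+\frac h2-\frac{h^2}{25.2}.$$

The required integrals are

$$
\begin{aligned}
-\int_0^2\log h\,dv&=2-2\log18+\tfrac{17}8\log17<2.23984,\\
\int_0^2h\,dv&=\tfrac{63}{64}+\tfrac9{1024}\log17<1.00928,\\
\int_0^2h^2\,dv&=\tfrac{81}{131072}\big(\tfrac{3472}3+\tfrac{16}{17}-4\log17\big)>0.7087 .
\end{aligned}
$$

Hence $I<1.66262+2.23984+0.50464-0.02812<4.379$.

### Step 2: a formula for $F$

For $u>0$ let

$$k(u)=\frac1{(1+u)^{2}}+\frac{\mathbf 1_{\{u<1/2\}}}{(1-u)^{2}},\qquad\text{so that}\qquad \frac{F(x)}x=\int_0^\infty\ell(y)k(xy)\,dy .$$

For $u<1/2$ we have $k(u)=2+\sum_{j\ge1}2(2j+1)u^{2j}$. Write $k=2-(2-k)$, and in the second term write $\ell=\ell_0-(\ell_0-\ell)$. For $0<x\le1$ this gives

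$$
\frac{F(x)}x=m_0-\frac9{16}\Lambda(8x)-\sum_{j\ge1}c_jx^{2j}, \tag{8}
$$

where

$$
m_0=2\int_0^\infty\ell\,dy,\qquad
\Lambda(c)=\int_0^\infty\frac{c\,(2-k(u))}{u(u+c)}\,du,\qquad
c_j=2(2j+1)\int_0^{1/2}(\ell_0-\ell)\,y^{2j}dy .
$$

All $c_j$ are nonnegative, because on $(0,\frac12)$

$$\ell(y)\le2\log\frac{0.66}y\le\frac{1.32}{ey}<\frac1{2y}<\ell_0(y).$$

To evaluate the constants, put $Q_j=\int_0^{1/2}y^{2j}(1+\frac32y^2)^{-1}dy$. Then

$$Q_0=\tfrac2{\sqrt6}\arctan\tfrac{\sqrt6}4,\qquad Q_{j+1}=\tfrac23\Big(\frac{2^{-2j-1}}{2j+1}-Q_j\Big).$$

Integration by parts gives

$$
m_0=\log\tfrac{22}{13}+4Q_0+\tfrac98\log17,\qquad
c_j=9(2j+1)\int_0^{1/2}\frac{y^{2j-1}}{y+8}\,dy-4^{-j}\log\tfrac{22}{13}-4Q_j .
$$

To five decimals, $m_0=5.50801$, $c_1=0.13659$, $c_2=0.03103$ and $c_3=0.00778$. So (8) implies

$$
\frac{F(x)}x\le5.5081-E(x),\qquad E(x):=\tfrac9{16}\Lambda(8x)+0.136x^2+0.031x^4+0.007x^6. \tag{9}
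$$

For $c\ne1$, partial fractions give

$$
\Lambda(c)=2\log c+\frac1{c-1}+\frac1{c+1}-\frac{\log c}{(c-1)^2}+\frac{\log(2+1/c)}{(c+1)^2}. \tag{10}
$$

Differentiating,

$$
c\Lambda'(c)=2-\frac{c+1}{(c-1)^2}+\frac{2c\log c}{(c-1)^3}-\frac{c}{(c+1)^2}-\frac1{(2c+1)(c+1)^2}-\frac{2c\log(2+1/c)}{(c+1)^3}. \tag{11}
$$

### Step 3: $E$ is a convex function of $\log x$

It suffices to show that $c\Lambda'(c)$ is increasing. Define

$$
V(u)=\begin{cases}\dfrac{2u}{1-u^2}+2\log\dfrac{1+u}{1-u},&0\le u\le\frac12,\\[3mm]
\dfrac2u-\displaystyle\int_u^\infty\frac{dt}{t^2(1+t)^2},&u\ge\frac12.\end{cases}
$$

Both formulas give $\frac43+2\log3$ at $u=\frac12$. Also $V'=(k-2)/u^2$ and $V(0)=V(\infty)=0$. Integrating by parts, we get $\Lambda(c)=\int_0^\infty V(u)\,c^2(u+c)^{-2}du$. Hence

$$c\Lambda'(c)=\int_0^\infty cv\,V(cv)\,\frac{2\,dv}{(1+v)^3}.$$

So it is enough that $uV(u)$ is increasing. This is clear for $u\le\frac12$. For $u\ge\frac12$ it follows from

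$$uV(u)=2-\int_1^\infty\frac{d\tau}{\tau^{2}(1+u\tau)^{2}}.$$

### Step 4: a finite check

For $\kappa\ge0$ put

$$R_\kappa(x)=5.5081-\frac A{1+x}-\kappa(1-\log x).$$

If $E(x)\ge R_\kappa(x)$, then (9) gives $G(x)\le A+\kappa x(1-\log x)\le A+\kappa$. It therefore suffices to prove

$$E\ge R_0\ \text{ on }(0,0.51],\qquad E\ge R_{0.102}\ \text{ on }[0.51,1].$$

For $x\le0.0057$ we have $R_0(x)<0\le E(x)$. Elsewhere we use the tangent bound from Step 3,

$$E(x)\ge T_a(x):=E(a)+aE'(a)\log(x/a).$$

On $(0,1]$, $R_\kappa$ is a convex function of $\log x$, so $T_a-R_\kappa$ is a concave function of $\log x$. It is therefore positive on an interval if it is positive at both endpoints. Formulas (9)–(11) give the following values, rounded to the places shown.

| interval | $\kappa$ | $a$ | $E(a)$ | $aE'(a)$ | $T_a-R_\kappa$, left end | $T_a-R_\kappa$, right end |
|---|---|---|---|---|---|---|
| $[0.0057,\,0.017]$ | 0 | 0.01 | 0.03615 | 0.05383 | 0.0064 | 0.0040 |
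| $[0.017,\,0.055]$ | 0 | 0.025 | 0.12976 | 0.16724 | 0.0046 | 0.0047 |
| $[0.055,\,0.22]$ | 0 | 0.1 | 0.59291 | 0.53133 | 0.0183 | 0.0447 |
| $[0.22,\,0.51]$ | 0 | 0.5 | 1.82723 | 0.99826 | 0.0406 | 0.0078 |
| $[0.51,\,0.7]$ | 0.102 | 0.5 | 1.82723 | 0.99826 | 0.1785 | 0.0522 |
| $[0.7,\,1]$ | 0.102 | 1 | 2.63759 | 1.44898 | 0.0099 | 0.0015 |

All entries in the last two columns are positive. This proves Lemma 5. ∎

## 5. The inverse matrix

The remaining proofs use the diagonal of $L^{-1}$. When $L(X,p)>0$, write

$$m_X(x)=\big(L(X,p)^{-1}\big)_{xx}=\max_z\big(2\operatorname{Re}z_x-z^*L(X,p)z\big)>0.$$

The variational formula shows that if $L(X',p)>0$, then

$$
m_X(x)\le m_{X'}(x)\qquad(x\in X\subset X'). \tag{12}
$$

**Lemma 6.** Suppose that $L=L(X,p)>0$.

(a) $\mathbf 1^*L^{-1}\mathbf 1=\operatorname{tr}L^{-1}$.

(b) For $y\notin X$, the matrix $L(X\cup\{y\},p)$ is positive definite if and only if
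$$p(y)-\sum_{x\in X}\frac{m_X(x)}{(y-x)^2}>0 .$$
In that case the left side equals $1/m_{X\cup\{y\}}(y)$.

*Proof.* For every matrix $U$ we have $\operatorname{tr}(L^{-1}[U,L])=0$. Taking $U=D$ and using (4) gives (a).

Now take $U=(y-D)^{-1}$ and $r=U\mathbf 1$. Then $[U,L]=i(rr^*-U^2)$, so

$$r^*L^{-1}r=\sum_{x\in X}\frac{m_X(x)}{(y-x)^2}.$$

The Schur complement of $L$ in $L(X\cup\{y\},p)$ is $p(y)-r^*L^{-1}r$. This proves (b). ∎

Part (b) is the recursion for matching polynomials familiar from Heilmann and Lieb [HL]. It reflects the expansion of $\det L$ over matchings, known from the theory of the Calogero–Moser system [SK]. Preissmann and Lévêque [PL] prove related results on the determinant and the norm.

**Lemma 7.** Let $S=\{\lambda_1,\dots,\lambda_K\}$ and $B$ be disjoint finite sets, with $B$ possibly empty, and suppose $L(S\cup B,p)>0$. Suppose that $t_j>0$ and $\tilde p_j\in\mathbb R$ satisfy

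$$
\frac{t_jt_k}{(\lambda_j-\lambda_k)^2}\ge\frac1{(j-k)^2}\quad(j\ne k),\qquad
\tilde p_j\ge t_j\Big(p(\lambda_j)-\sum_{x\in B}\frac{m_B(x)}{(\lambda_j-x)^2}\Big).
$$

Then $\tilde L=L(\{1,\dots,K\},\tilde p)$ is positive definite, and $m_{S\cup B}(\lambda_j)\ge t_j(\tilde L^{-1})_{jj}$ for all $j$.

*Proof.* For $T\subset\{1,\dots,K\}$ put $X_T=B\cup\{\lambda_j:j\in T\}$. We show by induction on $|T|$ that $L(T,\tilde p)>0$, and that the diagonal $\tilde m_T$ of its inverse satisfies $m_{X_T}(\lambda_j)\ge t_j\tilde m_T(j)$ for $j\in T$.

Let $j\in T$ and $T'=T\setminus\{j\}$. By Lemma 6(b), (12) and the inductive hypothesis,

$$
0<\frac{t_j}{m_{X_T}(\lambda_j)}
=t_j\Big(p(\lambda_j)-\sum_{x\in X_{T'}}\frac{m_{X_{T'}}(x)}{(\lambda_j-x)^2}\Big)
\le\tilde p_j-\sum_{k\in T'}\frac{\tilde m_{T'}(k)}{(j-k)^2}.
$$

By Lemma 6(b) again, $L(T,\tilde p)>0$ and the right side equals $1/\tilde m_T(j)$. ∎

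For $\mu>\pi$ put $A_K(\mu)=L(\{1,\dots,K\},\mu)$. This matrix is positive definite by Schur's inequality.

**Lemma 8.** (a) For fixed $\mu>\pi$,
$$\liminf_{K\to\infty}\frac{\operatorname{tr}A_K(\mu)^{-1}}K\ge\frac1{2\pi}\log\frac{\mu+\pi}{\mu-\pi}.$$

(b) For fixed $c>0$ and $0<\eta\le\frac12$, we have $\operatorname{tr}A_K(\pi+cK^{-\eta})^{-1}\gg K\log K$.

*Proof.* Write $A_K=A_K(\mu)$, and let $u_\theta=K^{-1/2}(e^{-ij\theta})_{j=1}^K$. Then $u_\theta^*A_Ku_\theta=\mu-s_K(\theta)$, where

$$s_K(\theta)=2\sum_{k=1}^{K-1}\Big(1-\frac kK\Big)\frac{\sin k\theta}k.$$

The function $s_K$ is odd. By partial summation, $s_K(\theta)=\pi-\theta+O(1/(K\theta))$ for $0<\theta\le\pi$. By Cauchy–Schwarz,

$$
\frac{\operatorname{tr}A_K^{-1}}K=\frac1{2\pi}\int_{-\pi}^\pi u_\theta^*A_K^{-1}u_\theta\,d\theta\ge\frac1{2\pi}\int_{-\pi}^\pi\frac{d\theta}{\mu-s_K(\theta)}.
$$

Fatou's lemma gives (a). In (b), the denominator is positive everywhere and is $O(\theta)$ for $K^{-\eta}\le\theta\le\pi$. ∎

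## 6. The lower bound

Rodgers [R] places one isolated point next to a very fine arithmetic progression. We place a block of seven points between very small copies of a nearly extremal configuration. This implicitly uses arbitrarily many scales.

Suppose, for a contradiction, that $C<\mu:=3.1501$.

A *packing* of an interval $J$ is a finite set $X$ with weights $\delta(x)>0$ such that each interval $(x-\delta(x),x+\delta(x))$ lies in $J$ and contains no other point of $X$. For a packing put $p=\mu/\delta$. Since $C<\mu$, we have $L(X,p)>0$. Call $\operatorname{tr}L(X,p)^{-1}$ the *mass* of the packing.

Let $b$ be the supremum of the masses of the packings of $[0,1]$. By scaling, every packing of $J$ has mass at most $b|J|$.

**The number $b$ is finite.** Given a packing $X$ of $[0,1]$, adjoin the point $2$ with weight $1$. The result is a packing of $[0,3]$. So Lemma 6(b) gives $\mu>\frac14\sum_xm_X(x)$.

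**We have $b>1.05$.** The set $\{1,\dots,K\}$ with unit weights is a packing of $[0,K+1]$. By Lemma 8(a),

$$
b\ge\frac1{2\pi}\log\frac{\mu+\pi}{\mu-\pi}=1.051\ldots \tag{13}
$$

**An inequality for $b$.** Take a packing of $[0,1]$ with mass $b'$, and positive integers $R$ and $n$. Divide $\Omega=[-R,0]\cup[8,8+R]$ into intervals of length $1/n$, and put a scaled copy of the packing in each. Let $B$ be the union of these copies. Let $S=\{1,\dots,7\}$, with unit weights. Then $S\cup B$ is a packing of $[-R,8+R]$.

By (12), the sum of $m_B(x)$ over any one copy is at least $b'/n$. Hence

$$\sum_{x\in B}\frac{m_B(x)}{(j-x)^2}\ge b'v_j\qquad(1\le j\le7),$$

where $v_j$ is the lower Riemann sum of $\int_\Omega(j-x)^{-2}dx$ for our subdivision.

Apply Lemma 7 with $t_j=1$ and $\tilde p_j=\mu-b'v_j$. Together with (12), it shows that $\tilde L>0$ and that the mass of $S\cup B$ is at least $2Rb'+\operatorname{tr}\tilde L^{-1}$. This mass is at most $(2R+8)b$. So, by Cauchy–Schwarz and Lemma 6(a), every $z\in\mathbb C^7$ satisfies

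$$
\Big|\sum_jz_j\Big|^2\le(\operatorname{tr}\tilde L^{-1})\,z^*\tilde Lz\le\big(8b+2R(b-b')\big)\,z^*\tilde Lz .
$$

Let $b'\to b$, then $n\to\infty$, and then $R\to\infty$. We obtain

$$
\Big|\sum_jz_j\Big|^2\le8b\Big(z^*A_7(\mu)z-b\sum_{j=1}^7\Big(\frac1j+\frac1{8-j}\Big)|z_j|^2\Big). \tag{14}
$$

**The contradiction.** Take

$$z=(-1+9i,\ 6+9i,\ 10+5i,\ 11,\ 10-5i,\ 6-9i,\ -1-9i).$$

Then $\sum z_j=41$ and $\sum|z_j|^2=769$, and the last sum in (14) equals $537.26\ldots$. For $d=1,\dots,6$, the sums $\sum_j\operatorname{Im}(\overline{z_{j+d}}\,z_j)$ are $356,\ 488,\ 438,\ 278,\ 90,\ -18$. Hence

$$z^*A_7(\mu)z=769\mu-2\Big(356+\frac{488}2+\frac{438}3+\frac{278}4+\frac{90}5-\frac{18}6\Big)=769\mu-1661<762 .$$

So (14) gives

$$1681\le8b\,(762-537b).$$

The right side is decreasing for $b\ge1.05$, and at $b=1.05$ it equals $1664.46$. This contradicts (13). Therefore $C\ge3.1501$, and Theorem 1 is proved. ∎

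## 7. Proofs of Theorems 3 and 4

**Proof of Theorem 3.** Suppose such $K$ and $\eta$ exist. By decreasing $\eta$ and increasing $K$, we may assume that $\eta\le\frac12$ and that all the matrices in question are positive definite.

For $h\ge1$ put $H=2^h$ and $S_h=\{\log n:H<n\le2H\}$. The logarithmic mean is at least the geometric mean, so

$$\frac1{mn\log^2(m/n)}\ge\frac1{(m-n)^2}\qquad(m\ne n).$$

Thus Lemma 7 applies to $S_h$ with $B=\emptyset$, $t_j=1/(H+j)$ and $\tilde p_j=\pi+KH^{-\eta}$. With Lemma 8(b), it gives

$$\sum_{x\in S_h}m_{S_h}(x)\ge\frac1{2H}\operatorname{tr}A_H(\pi+KH^{-\eta})^{-1}\gg h .$$

Now apply Lemma 6(b) with $y=\log1=0$ and $X=S_1\cup\dots\cup S_r$. Using (12), we get

$$\pi+K>\sum_{x\in X}\frac{m_X(x)}{x^2}\gg\sum_{h=1}^r\frac h{(h+1)^2}.$$

This is false for large $r$. The last assertion of the theorem follows because $1/\delta_n\le n+1$ when $\lambda_n=\log n$. ∎

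**Proof of Theorem 4.** Write $J_x$ for the interval with midpoint $x$, and put $p(x)=4/|J_x|$. We show by induction on $|X|$ that $L(X,p)>0$ and that $m_X(x)\le|J_x|/2$ for all $x\in X$.

Let $y\in X$ and $X'=X\setminus\{y\}$. By the inductive hypothesis, convexity and disjointness,

$$
\sum_{x\in X'}\frac{m_{X'}(x)}{(y-x)^2}\le\frac12\sum_{x\in X'}\int_{J_x}\frac{dt}{(y-t)^2}\le\frac12\int_{\mathbb R\setminus J_y}\frac{dt}{(y-t)^2}=\frac2{|J_y|}.
$$

By Lemma 6(b), $L(X,p)>0$ and $1/m_X(y)\ge2/|J_y|$. This completes the induction.

For sharpness, suppose that the best constant is less than some $\mu<4$. Repeat the argument of Section 6. A packing of $J$ now means a finite family of disjoint open subintervals $J_x\subset J$, with $p(x)=\mu/|J_x|$. The supremum $b$ of the masses of the packings of $[0,1]$ is again finite, as one sees by adjoining the interval $(1,2)$.

Take $S=\{1\}$ with $J_1=(\frac12,\frac32)$, and take $\Omega=[\frac12-R,\frac12]\cup[\frac32,\frac32+R]$. Since $|J_1|=1$ and $\int_{\mathbb R\setminus J_1}(1-t)^{-2}dt=4$, the analogue of (14) is

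$$1\le b(\mu-4b).$$

But $b(\mu-4b)\le\mu^2/16<1$, a contradiction. ∎
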